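# A convex Gaussian min–max theorem for arbitrary covariance, and the phase transitions of multiclass logistic regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a convex Gaussian min–max theorem for Gaussian matrices with arbitrary covariance. Its error bound is explicit and uniform over all convex–concave objectives. A special case is a general matrix version of the theorem. We deduce a sharp phase transition for every closed convex cone of matrices whose columns share one Gaussian measurement matrix. We then determine, for any fixed number of classes, the thresholds for existence of the multinomial logistic MLE and for linear separability.

## 1. The problem and previous results

The convex Gaussian min–max theorem (CGMT) [11, 20] evaluates

$$\Phi=\min_{w\in\mathcal W}\max_{u\in\mathcal U}\{u^\top Xw+\psi(w,u)\}$$

when $X\in\mathbb R^{n\times d}$ has i.i.d. Gaussian entries. Throughout, $\mathcal W$ and $\mathcal U$ are nonempty, compact and convex, and $\psi$ is continuous and convex–concave.

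Sterzinger [18], building on [17], analyses penalised binary logistic regression by conditioning on the signal directions, so that the rest of the design is a fresh Gaussian matrix. He then reads off the estimator from the values of modified min–max problems. With three or more classes the conditioning still works. However, the remaining bilinear form is $\langle U,GW\rangle$ with matrix variables, and the CGMT does not apply. The 2026 survey [14] asks whether a general matrix analogue of the CGMT can be developed. We supply one, and use the conditioning method to settle the multiclass threshold problem.

The best previous results known to me are these.

* **Extensions of the CGMT.** Akhtiamov et al. [2] allow independent blocks. Mallory, Huang and Austern [15] allow a covariance that is a sum of $M$ Kronecker products of positive semidefinite matrices, losing a factor $2^M$. This class excludes $W\mapsto GW$. Bosch and Panahi [8] treat a family of matrices with repeated features, including regression with vector labels, complex variables and convolutions.
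* **Multi-index risk minimisation** has been analysed by message passing [13] and by the Kac–Rice formula [4], under structural and regularity assumptions on the objective.
* **Cones.** For cones of vectors, the transition occurs at the statistical dimension [3].
* **Logistic regression.** The two-class threshold is due to Cover [10] and to Candès and Sur [9], and [12] extends it to single-index models. For more classes, Tan and Bellec [19] assume that a bounded MLE exists, and [4] ties this to the solvability of a nonlinear system.

The new results are Theorems 1, 4 and 5. The structured special cases in Corollaries 2 and 3(ii) overlap in scope with [8]. Our errors are polynomially small relative to the natural scale, but larger than in the classical i.i.d. theory. We make no claim for nonconvex $\psi$.

We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_1$ for the trace norm.

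## 2. Results

### The min–max theorem

Write a centred Gaussian matrix as a finite sum $X=\sum_a\gamma_aA_a$ with i.i.d. standard $\gamma_a$. Let $\mathcal S(M)=\mathbb E\,XMX^\top$, with adjoint $\mathcal S^*$, and set

$$\sigma^2=\max(\|\mathcal S(I)\|,\|\mathcal S^*(I)\|),\qquad \sigma_*^2=\max_{|u|=|w|=1}\mathbb E(u^\top Xw)^2,$$

$$\nu^2=\|\operatorname{Cov}(\operatorname{vec}X)\|,\qquad r=\operatorname{rank}\mathcal S .$$

Work on a probability space generated by countably infinitely many independent Gaussians, including the $\gamma_a$. Let $\mathcal H\subset L^2$ be their closed linear span. Choose linear isometries $p_a,p'_a:L^2\to\mathcal H$ whose ranges are orthogonal to each other and to all the $\gamma_a$. They act coordinatewise on random vectors. Put

$$\xi(w)=\sum_aA_a\,p_aw,\qquad \eta_0(u)=\sum_aA_a^\top p'_au,\qquad \eta_1(u)=\sum_aA_a^\top p_au .$$

For $\iota\in\{0,1\}$ define the auxiliary value

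$$\phi_\iota=\min_{w}\max_{u}\ \mathbb E\big[\psi(w,u)+\langle u,\xi(w)\rangle+\langle w,\eta_\iota(u)\rangle\big],\tag{1}$$

where $w$ and $u$ range over random elements of $\mathcal W$ and $\mathcal U$. This is a continuous convex–concave game on weakly compact convex sets, so it has a saddle point. The isometries replace the $\gamma_a$ by free circular ($\iota=0$) or semicircular ($\iota=1$) operators. The following theorem is thus a nonlinear analogue of intrinsic freeness [5].

**Theorem 1.** *If $\mathcal W$ and $\mathcal U$ lie in the unit balls, then*

$$\text{(a)}\quad|\mathbb E\Phi-\phi_1|\le5\big(\sqrt{n+d}\;\nu\sigma\sigma_*\big)^{1/3},\qquad\text{(b)}\quad|\mathbb E\Phi-\phi_0|\le6\big(\sqrt r\,\sigma^2\sigma_*\big)^{1/3}.$$

Gaussian concentration adds $\mathbb P(|\Phi-\mathbb E\Phi|>s\sigma_*)\le2e^{-s^2/2}$. For other radii, the errors are multiplied by the product of the radii.

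For every covariance with $\nu\le1$, the error in (a) is at most $5(n+d)^{1/3}$. The natural scale of the bilinear term is $\sigma$, typically of order $\sqrt{n+d}$.

**Corollary 2 (matrix CGMT).** *Let $G\in\mathbb R^{n\times d}$, $g\in\mathbb R^{n\times k}$, $h\in\mathbb R^{d\times k}$ be independent standard Gaussian matrices. Let $\mathcal W\subset\mathbb R^{d\times k}$ and $\mathcal U\subset\mathbb R^{n\times k}$ lie in the Frobenius unit balls. Then $\mathbb E\min_W\max_U\{\langle U,GW\rangle+\psi\}$ is within $6(k\max(n,d))^{1/3}$ of*

$$\begin{aligned}\inf_Q\sup_P\sup_{A\succeq0}\inf_{B\succeq0}\mathbb E\min_{W\in\mathcal W}\max_{U\in\mathcal U}\Big\{&\psi(W,U)+\langle U,gQ^{1/2}\rangle+\langle W,hP^{1/2}\rangle\\&+\tfrac12\langle A,W^\top W-Q\rangle-\tfrac12\langle B,U^\top U-P\rangle\Big\}.\end{aligned}\tag{2}$$

*Here $Q$ ranges over the $k\times k$ matrices with $\operatorname{tr}Q\le2$ and $Q\succeq W^\top W$ for some $W\in\mathcal W$. The range of $P$ is defined likewise from $\mathcal U$.*

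**Corollary 3.** *Let $\mathcal W$ and $\mathcal U$ lie in the unit balls.*

*(i) Suppose $\psi$ is $\alpha$-strongly convex in $w$. Let $\hat w$ and $w_*$ be the minimisers in $\Phi$ and in (1), and let $\epsilon$ be the corresponding bound in Theorem 1. Their laws satisfy $W_2^2(\hat w,w_*)\le4\epsilon/\alpha$, where $W_2$ is the Wasserstein distance.*

*(ii) Let $X$ be a complex $n\times d$ matrix with i.i.d. $N(0,1)$ real and imaginary parts, viewed as a real operator. Replacing it by a real standard Gaussian $2n\times2d$ matrix changes $\mathbb E\Phi$ by at most $17\max(n,d)^{1/3}$.*

### Cones of matrices

Let $\mathcal K\subset\mathbb R^{N\times k}$ be a closed convex cone. A *witness at level $\lambda>0$* consists of a square-integrable random $W\in\mathcal K$ and a standard Gaussian $H\in\mathbb R^{N\times k}$ such that

$$M:=\mathbb E\,H^\top W\ne0,\qquad M^\top M\succeq\lambda\,\mathbb E\,W^\top W .$$

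Let $\delta(\mathcal K)\in[0,N]$ be the supremum of such levels, or $0$ if there are none. Replacing $W$ by $\mathbb E[W\mid H]$ preserves a witness. For $k=1$, $\delta$ is the statistical dimension of [3].

**Theorem 4.** *Let $G\in\mathbb R^{m\times N}$ be standard Gaussian and let $\Delta=402k^2N^{8/9}$. With probability at least $1-(k+1)e^{-N^{2/3}/2}$:*

*(i) if $m\ge\delta(\mathcal K)+\Delta$, no nonzero $W\in\mathcal K$ satisfies $GW=0$;*

*(ii) if $m\le\delta(\mathcal K)-\Delta$, some nonzero $W\in\mathcal K$ satisfies $GW=0$.*

### Multinomial logistic regression

Fix $K\ge2$ and put $k=K-1$. Let $(x_i,y_i)_{i\le n}$ be i.i.d., with $x_i$ a nondegenerate Gaussian vector in $\mathbb R^p$ and

$$\mathbb P(y_i=j\mid x_i)\propto\exp(b_j+\theta_j^\top x_i),\qquad j=1,\dots,K.$$

Assume $p/n\to\kappa\in(0,1)$. Assume that the mean and covariance of the score vector $(b_j+\theta_j^\top x_i)_j$ converge to $\beta$ and $\Gamma$, where $\Gamma$ may be singular. Intercepts are fitted. The data are *separable* if some affine scores rank the true class strictly first at every sample.

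In the limiting model, $\tilde z\sim N(0,I_K)$, $z=(1,\tilde z)$, and $y$ has scores $\beta+\Gamma^{1/2}\tilde z$. Let

$$V=\{v\in\mathbb R^K:\textstyle\sum_jv_j=0\}\cong\mathbb R^k,\qquad C_j=\{v\in V:v_j\ge v_l\text{ for all }l\},$$

and let $C_j^*=\{u\in V:\langle u,v\rangle\ge0\text{ for all }v\in C_j\}$. Let $h$ be standard Gaussian in $V$, independent of $(z,y)$.

For a square-integrable random $v\in V$, put $\bar v=v-\mathbb E[vz^\top]z$ and $M_v=\mathbb E\,hv^\top$. Let $\lambda(v)$ be the largest $\lambda$ with $M_v^\top M_v\succeq\lambda\,\mathbb E\,\bar v\bar v^\top$, with $\lambda(v)=0$ if $M_v=0$. Define

$$\kappa_{\rm MLE}=1-\sup\{\lambda(v):v\in C_y\},\qquad\kappa_{\rm sep}=\sup\{\lambda(u):u\in C_y^*,\ \mathbb E\,uz^\top=0\}.\tag{3}$$

By conditional expectation, it suffices to consider functions of $(z,y,h)$.

**Theorem 5.** *With probability tending to one:*

*(i) the MLE exists if $\kappa<\kappa_{\rm MLE}$, and does not exist if $\kappa>\kappa_{\rm MLE}$;*

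*(ii) the data are separable if $\kappa>\kappa_{\rm sep}$, and are not separable if $\kappa<\kappa_{\rm sep}$.*

*If $K=2$, or if $\beta=0$ and $\Gamma$ is a multiple of $I$, then*

$$\kappa_{\rm MLE}=\kappa_{\rm sep}=\frac1{K-1}\min_{F\text{ linear}}\mathbb E\operatorname{dist}^2(h+Fz,C_y).\tag{4}$$

For $K=2$, formula (4) is the Candès–Sur curve. For three equally likely classes independent of $x$, the minimum is at $F=0$ and $C_y$ is a planar wedge of angle $2\pi/3$. The threshold is then $5/12$, in place of Cover's $1/2$.

The two thresholds can differ. Take $\Gamma=0$ and class probabilities $(\varepsilon,\frac{1-\varepsilon}2,\frac{1-\varepsilon}2)$. The two large classes must be separated, so $\kappa_{\rm sep}\ge(1-\varepsilon)/2$. Separating only the rare class already destroys the MLE, so the binary formula gives $\kappa_{\rm MLE}\to0$ as $\varepsilon\to0$.

## 3. Proof of Theorem 1

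We interpolate between $X$ and the auxiliary model inside one convex–concave game. The argument draws on Hilbert-space formulations [16], the "Gaussian plus correction" description of matrix products [21], adaptive interpolation [6] and Bolthausen's iteration [7].

Assume $X\neq0$ and fix $\iota$. Write $z=(w,u)$ and

$$\hat A_a=\begin{pmatrix}0&A_a^\top\\A_a&0\end{pmatrix},\qquad\hat X=\sum_a\gamma_a\hat A_a,\qquad\mathcal T_1(M)=\sum_a\hat A_aM\hat A_a .$$

Let $\mathcal T_0(M)$ be the block-diagonal part of $\mathcal T_1(M)$, and let $\mathcal T=\mathcal T_\iota$. The map $\mathcal T$ is self-adjoint and commutes with transposition. The diagonal blocks of $\mathcal T(M)$ are $\mathcal S^*(M_{uu})$ and $\mathcal S(M_{ww})$.

The vectors $\zeta(z)=(\eta_\iota(u),\xi(w))$ are centred, jointly Gaussian and independent of $X$, with

$$\mathbb E\,\zeta(z)\zeta(z')^\top=\mathcal T(\mathbb E\,zz'^\top).$$

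### Step 1: smoothing

Both $\mathbb E\Phi$ and $\phi_\iota$ have the form $\min_w\max_u\{\mathbb E\psi+\mathsf B(w,u)\}$ over random $w,u$. Here $\mathsf B$ is bilinear. On variables with values in the unit balls, it is $C$-Lipschitz in each argument for the $L^2$ norm, for some finite $C$. The function

$$\psi^L(w,u)=\min_{w'\in\mathcal W}\max_{u'\in\mathcal U}\Big\{\psi(w',u')+\tfrac L2|w-w'|^2-\tfrac L2|u-u'|^2\Big\}$$

is convex–concave on the whole space.

Replacing $(\psi,\mathcal W,\mathcal U)$ by $\psi^L$ on the unit balls changes either value by at most $C^2/(2L)$. For the upper bound, keep the optimal $w$, take $w'=w$, and use $Cs-Ls^2/2\le C^2/(2L)$ with $s=\|u-u'\|_{L^2}$. The lower bound is symmetric.

After mollifying, we may therefore assume that $\psi$ is smooth everywhere and that $\mathcal W,\mathcal U$ are the unit balls. For $\mu>0$ set

$$\psi_\mu=\psi-\mu\sqrt{1-|w|^2}+\mu\sqrt{1-|u|^2}.$$

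This function is $\mu$-strongly convex–concave, and $|\psi_\mu-\psi|\le\mu$.

### Step 2: the pointwise saddle

Call a symmetric matrix $D$ *admissible* if $D_{ww}\succeq0$ and $D_{uu}\preceq0$. For such $D$, the function $\psi_\mu(z)+\frac12z^\top Dz+\langle x,z\rangle$ has a unique saddle point $\mathsf z(D,x)$. It is interior, because the square roots have infinite slope at the boundary. Hence

$$\nabla\psi_\mu(\mathsf z)+D\mathsf z+x=0.\tag{5}$$

By the implicit function theorem, $\mathsf z$ is smooth and its variation is

$$\dot{\mathsf z}=R(\dot x+\dot D\mathsf z),\qquad R=-(\nabla^2\psi_\mu(\mathsf z)+D)^{-1}.\tag{6}$$

Let $J=\operatorname{diag}(I_d,-I_n)$. The symmetric part of $J(\nabla^2\psi_\mu+D)$ is at least $\mu I$. It follows that $\|R\|\le1/\mu$ and that $-R$ is admissible. Consequently $\mathcal T(R)$ is admissible.

### Step 3: the interpolating saddle

For $t\in[0,1]$ let $f(t)$ be the value, and $z_t$ the unique saddle point, of

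$$\mathcal L_t(z)=\mathbb E\Big[\psi_\mu(z)+\tfrac{\sqrt t}2z^\top\hat Xz+\sqrt{1-t}\,\langle z,\zeta(z)\rangle\Big].$$

Then $|f(1)-\mathbb E\Phi|\le\mu$ and $|f(0)-\phi_\iota|\le\mu$. We now identify $z_t$.

Consider the following equations for a pair of matrices $(Q,\bar R)$:

$$\begin{gathered}D=\sqrt t\,\hat X+(1-t)\mathcal T(\bar R),\qquad x=\sqrt{1-t}\,\mathcal T(Q)^{1/2}g,\\ Q=\mathbb E\,\mathsf z(D,x)\mathsf z(D,x)^\top,\qquad\bar R=\mathbb E\,R(D,x).\end{gathered}\tag{7}$$

Here $g$ is standard Gaussian and independent of $X$. The right-hand sides define a continuous self-map of the compact convex set where $Q\succeq0$, $\operatorname{tr}Q\le2$, $\|\bar R\|\le1/\mu$ and $-\bar R$ is admissible. By Brouwer's theorem a solution exists. Fix any solution.

The map $\Psi(z)=\mathsf z(D,\sqrt{1-t}\,\zeta(z))$ preserves the nonempty closed set $\mathcal Z=\{z\in L^2:\mathbb E\,zz^\top=Q\}$. For $z\in\mathcal Z$ and $z'\in L^2$, Gaussian integration by parts gives

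$$\mathbb E\,\Psi(z)\zeta(z')^\top=\sqrt{1-t}\;\bar R\,\mathcal T(\mathbb E\,zz'^\top).\tag{8}$$

We claim that $\Psi$ is a contraction. For $z,z'\in\mathcal Z$ let $e=z-z'$ and $e_+=\Psi(z)-\Psi(z')$. The matrix $\Lambda=\operatorname{diag}(D_{ww},-D_{uu})$ is deterministic and positive semidefinite. Subtract the two instances of (5) and pair with $Je_+$:

$$e_+^\top(\Lambda+\mu I)e_+\le-\sqrt{1-t}\,\langle Je_+,\zeta(e)\rangle .$$

By (8), the right side has mean $-(1-t)\operatorname{tr}\big(J\bar R\,\mathcal T(\mathbb E\,ee^\top)\big)$. The symmetric part of $-J\bar R$ is $\operatorname{diag}(-\bar R_{ww},\bar R_{uu})$, so this mean equals $\mathbb E\,e^\top\Lambda e$. Thus $\Psi$ is a strict contraction for the norm $(\mathbb E\,e^\top(\Lambda+\mu I)e)^{1/2}$, and it has a fixed point $z$.

By (8), $\mathbb E\langle z,\zeta(z')\rangle=\sqrt{1-t}\,\mathbb E\langle z',\mathcal T(\bar R)z\rangle$ for every $z'$. So the $L^2$ gradient at $z$ of the bilinear part of $\mathcal L_t$ is $Dz+\sqrt{1-t}\,\zeta(z)$. By (5), this equals $-\nabla\psi_\mu(z)$. Convexity and concavity now show that $z=z_t$.

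In particular, for any solution of (7) at $t=0$,

$$f(0)=\mathbb E\,\psi_\mu(\mathsf z)+\langle\bar R,\mathcal T(Q)\rangle.\tag{9}$$

### Step 4: the derivative

The saddle inequalities give

$$(\mathcal L_{t'}-\mathcal L_t)(w_{t'},u_t)\le f(t')-f(t)\le(\mathcal L_{t'}-\mathcal L_t)(w_t,u_{t'}),$$

with slack at least $\frac\mu2\|z_t-z_{t'}\|_{L^2}^2$ in each inequality. So $f$ and $z_t$ are continuous on $[0,1]$, and $f'(t)=(\partial_t\mathcal L_t)(z_t)$ on $(0,1)$.

Write $z=z_t$. Integration by parts in the $\gamma_a$, using (6), gives

$$\mathbb E\,z^\top\hat Xz=2\sqrt t\,\mathbb E\langle R,\mathcal T_1(zz^\top)\rangle.$$

Combining this with (8),

$$f'(t)=\tfrac12\,\mathbb E\big\langle R,\ \mathcal T_1(zz^\top)-\mathcal T(Q)\big\rangle.\tag{10}$$

### Step 5: concentration

For $|w|,|u|\le1$ and $y=(y_w,y_u)$,

$$\mathbb E(y^\top\hat Xz)^2\le\sigma_*^2(|y_w|+|y_u|)^2.$$

Hence $\|\mathcal T_1(zz^\top)\|\le2\sigma_*^2$, and therefore $\|\mathcal T(Q)\|\le2\sigma_*^2$. By (6), the saddle in (7) is a Lipschitz function of $(\gamma,g)$ with constant $\ell=\sqrt2\sigma_*/\mu$. The Gaussian Poincaré inequality gives, for smooth $F$,

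$$\operatorname{Var}F(z_t)\le\ell^2\,\mathbb E|\nabla F(z_t)|^2.\tag{11}$$

*Proof of (a).* For deterministic $z$ put $c_{ijl}=\mathbb E\,\hat X_{ij}(\hat Xz)_l$. The derivative of $\mathcal T_1(zz^\top)_{il}$ in $z_j$ is $c_{ijl}+c_{lji}$. By the definition of $\nu$,

$$\sum_{i,j,l}c_{ijl}^2\le2\nu^2\,\mathbb E|\hat Xz|^2\le4\nu^2\sigma^2 .$$

Summing (11) over the entries gives $\mathbb E|\mathcal T_1(z_tz_t^\top-Q)|\le4\nu\sigma\ell$. Since $|R|\le\sqrt{n+d}/\mu$, equation (10) yields

$$|f'|\le2\sqrt2\,\sqrt{n+d}\;\nu\sigma\sigma_*/\mu^2 .$$

Choose $\mu^3=\sqrt{n+d}\,\nu\sigma\sigma_*$. The total error is at most $(2+2\sqrt2)\mu\le5\mu$.

*Proof of (b).* We use a standard fact. A random vector $Y$ in a normed space of dimension at most $r$ satisfies

$$\mathbb E\|Y\|^2\le r\sup_{\|\varphi\|_*\le1}\mathbb E\,\varphi(Y)^2 .$$

Indeed, on the span of its support choose coordinates with $\mathbb E\,YY^\top=I$. If the supremum is $s^2$, then $\|y\|\le s|y|$ in these coordinates, and $\mathbb E|Y|^2\le r$.

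Apply this to $Y=\mathcal S(ww^\top-Q_{ww})$ with the trace norm. For symmetric $M$ with $\|M\|\le1$ we have $\|\mathcal S^*(M)\|\le\sigma^2$. So (11) gives $\operatorname{Var}(w^\top\mathcal S^*(M)w)\le4\sigma^4\ell^2$, and $\mathbb E\|Y\|_1\le2\sqrt r\sigma^2\ell$. The other diagonal block in (10) satisfies the same bound.

The off-diagonal blocks are $\Xi=\sum_aA_awu^\top A_a$ and its transpose. For fixed $w,u$, this is the cross-covariance of $Xw$ and $X^\top u$. Therefore $\|\Xi\|\le\sigma_*^2$ and $\|\Xi\|_1\le\sigma^2$. Also $\Xi y=\mathcal S(wy^\top)u$, so $\Xi$ has rank at most $r$.

Choose $\mu^3=\sqrt r\sigma^2\sigma_*$. Then $\|\Xi\|_1\le\min(r\sigma_*^2,\sigma^2)\le\mu^2$, and (10) gives $|f'|\le(2\sqrt2+1)\mu$. The total error is at most $(3+2\sqrt2)\mu\le6\mu$. ∎

## 4. Proofs of the corollaries

**Corollary 2.** For $X:W\mapsto GW$ we have $\sigma^2=\max(n,d)$ and $\sigma_*=1$. The cross-covariance of $GW$ and $GW'$ depends linearly on $W^\top W'$, so $r\le k^2$. It remains to show that (2) equals $\phi_0$.

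Apply the minimax theorem twice, using weak compactness. The inner $\sup_A\inf_B$ becomes

$$\mathcal G(Q,P)=\max_U\min_W\mathbb E\big[\psi(W,U)+\langle U,gQ^{1/2}\rangle+\langle W,hP^{1/2}\rangle\big].$$

Here $W\in\mathcal W$ and $U\in\mathcal U$ are functions of $(g,h)$ with $\mathbb E\,W^\top W\preceq Q$ and $\mathbb E\,U^\top U\preceq P$, and the order of min and max is immaterial. We show $\inf_Q\sup_P\mathcal G\le\phi_0$. By symmetry $\sup_P\inf_Q\mathcal G\ge\phi_0$, and equality follows.

Let $\psi'$ be the approximation from Step 1, including the square-root terms. Below, $o(1)$ refers to $L\to\infty$, with $\mu$ and the mollification error tending to zero.

Let $(W_*,U_*)$ be the saddle in (7) at $t=0$, and let $Q_*=\mathbb E\,W_*^\top W_*$ and $P_*=\mathbb E\,U_*^\top U_*$. Its Gaussian fields are $\xi_*=gQ_*^{1/2}$ and an independent $\eta_*$ with i.i.d. $N(0,P_*)$ rows. The $uu$ block of $\mathcal T_0(\bar R)$ acts as $U\mapsto-UB_*$, where $(B_*)_{ab}=-\sum_l\mathbb E\,\partial(W_*)_{la}/\partial(\eta_*)_{lb}$.

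Given $P$, choose $C$ to maximise $\langle B_*,C\rangle$ subject to

$$\begin{pmatrix}P&C\\C^\top&P_*\end{pmatrix}\succeq0.$$

Couple $h$ and $\eta_*$ to be jointly Gaussian and independent of $g$, so that the rows of $(hP^{1/2},\eta_*)$ are i.i.d. with this covariance. For feasible $U$, the matrix $\mathbb E\,U^\top U_*$ is a candidate for $C$. Integration by parts therefore gives

$$\mathbb E\langle W_*,hP^{1/2}\rangle=-\langle B_*,C\rangle\le-\mathbb E\langle U,U_*B_*\rangle .$$

By (5), $U_*$ maximises $\psi'(W_*,\cdot)+\langle\cdot,\xi_*-U_*B_*\rangle$. Hence

$$\mathbb E\big[\psi'(W_*,U)+\langle U,\xi_*\rangle+\langle W_*,hP^{1/2}\rangle\big]\le\phi_0(\psi')=\phi_0+o(1).$$

By the definition of $\psi^L$, some random $W'\in\mathcal W$ satisfies

$$\psi(W',U)+\tfrac L2|W'-W_*|^2\le\psi'(W_*,U)+o(1).$$

Thus $\mathbb E|W'-W_*|^2=O(1/L)$, uniformly in $P$ and $U$. So $\mathbb E[W'\mid g,h]$ is feasible for one matrix $Q=Q_*+o(1)I$ that does not depend on $P$ or $U$. By convexity, $\sup_P\mathcal G(Q,P)\le\phi_0+o(1)$. ∎

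**Corollary 3.** (i) Kantorovich duality gives continuous functions $\varphi,\varphi'$ on $\mathcal W$ with

$$\varphi(w)=\min_{w'}\{\tfrac\alpha2|w-w'|^2-\varphi'(w')\},\qquad\tfrac\alpha2W_2^2=\mathbb E\varphi(\hat w)+\mathbb E\varphi'(w_*).$$

Since $\frac\alpha2|w|^2-\varphi$ is convex, $\psi-\varphi$ is convex–concave. Testing with $\hat w$ gives

$$\mathbb E\Phi(\psi-\varphi)\le\mathbb E\Phi(\psi)-\mathbb E\varphi(\hat w).$$

Testing (1) with an optimal $u_*$ and using strong convexity gives

$$\phi_\iota(\psi-\varphi)\ge\phi_\iota(\psi)+\mathbb E\varphi'(w_*).$$

Subtract, and apply Theorem 1 to both objectives.

(ii) By (7), (9) and Step 1, $\phi_0$ depends on $X$ only through the restrictions of $\mathcal S$ and $\mathcal S^*$ to symmetric matrices. These are determined by the variances of $u^\top Xw$, which equal $|u|^2|w|^2$ in both models. Apply Theorem 1(b) with $\sigma^2=2\max(n,d)$, $\sigma_*=1$, and $r\le2$ or $r=1$ respectively. ∎

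## 5. Proof of Theorem 4

### Part (i)

We prove (i) with the smaller gap $\Delta_0=400k^2N^{8/9}$. We may assume $m<N$, so that $k\le N^{1/18}$. Split $G$ into blocks $G_1,G_2$ with $m_1=m-m_2$ and $m_2=\lfloor\Delta_0/2\rfloor$ rows. Put $s=N^{-1/9}$.

We show that, in a suitable metric, $G_1$ leaves a cone of small Gaussian width. The block $G_2$ then eliminates that cone.

Let $\xi$ and $\eta=\eta_0$ be the maps of Section 2 for $W\mapsto G_1W$. Define an operator $\mathbf G$ on random matrices by

$$\mathbb E\langle U,\mathbf GW\rangle=\mathbb E\langle U,\xi(W)\rangle+\mathbb E\langle W,\eta(U)\rangle .$$

Its $L^2$ operator norm is at most $2\sqrt N$. The maps $\xi$, $\eta$ and $\mathbf G$ commute with right multiplication by constant matrices.

Let $H_0$ be an independent standard Gaussian matrix. Apply Theorem 1(b) to $W\mapsto(G_1W,s\langle H_0,W\rangle)$, with $\psi=0$ and $\mathcal U=\{(U,-1):|U|\le1\}$. Here $\sigma^2\le N$, $\sigma_*\le1$ and $r\le k^2$. For any compact convex $\mathcal W$ in the unit ball,

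$$\mathbb E\max_{W\in\mathcal W}\{s\langle H_0,W\rangle-|G_1W|\}\le\max_{W\in L^2(\mathcal W)}\mathbb E\big[s\langle H_*,W\rangle-|\mathbf GW|\big]+9(kN)^{1/3}.\tag{12}$$

The matrix $H_*$ is standard Gaussian; its entries are the variables $p'_a1$ belonging to $H_0$.

Set $\mathcal J(W)=\mathbb E[s\langle H_*,W\rangle-|\mathbf GW|-|W|^2]$. For $T\succ0$, let $W_T$ maximise $\mathcal J(WT^{-1/2})$ over $W\in L^2(\mathcal K)$. By strong concavity, which is locally uniform in $T$, the maximiser is unique and $L^2$-continuous in $T$.

**Claim.** *$W_T=0$ for some $T\succ0$.*

Suppose not. Let $\tilde W_T=W_T/\|W_TT^{-1/2}\|_{L^2}$ and $W'=\tilde W_TT^{-1/2}$. The matrix $Q'=\mathbb E\,W'^\top W'$ has trace one. Since $\mathcal J(W_TT^{-1/2})\ge0$, we have $\mathbb E|\mathbf GW'|\le s\sqrt{Nk}$.

Take $U=\xi(W')$, whose rows are i.i.d. $N(0,Q')$. Then $\eta(U)=\sqrt{m_1}\,HQ'^{1/2}$ for a standard Gaussian $H$. Put $M'=\mathbb E\,H^\top W'$. For a unit vector $c$, let $q=|Q'^{1/2}c|\le1$. Then

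$$\mathbb E\langle Uc,\mathbf GW'c\rangle=m_1q^2+\sqrt{m_1}\,c^\top Q'^{1/2}M'c\ \ge\ m_1q^2-\sqrt{m_1}\,q\,|M'c| .$$

Now $Uc=qg$ for a standard Gaussian vector $g$, and $\operatorname{Var}|g|\le1$. So the left side is at most

$$q\big(\sqrt{m_1}\,s\sqrt{Nk}+2\sqrt N\big)\le qb,\qquad b=3\sqrt k\,N^{8/9}.$$

It follows that $|M'c|^2\ge2\sqrt{m_1}\,q|M'c|-m_1q^2\ge m_1q^2-2b$. In terms of $Q_T=\mathbb E\,\tilde W_T^\top\tilde W_T$ and $M_T=\mathbb E\,H^\top\tilde W_T$,

$$M_T^\top M_T\succeq m_1Q_T-2bT,\qquad\operatorname{tr}(Q_TT^{-1})=1.\tag{13}$$

We now choose $T$ so that $Q_T$ absorbs the error term. Fix $\theta>0$. Since $Q_T\preceq T$, the continuous map

$$T\mapsto\frac{Q_T+\theta I}{\operatorname{tr}(Q_T+\theta I)}$$

preserves the set $\{T:\operatorname{tr}T=1,\ T\succeq\theta(1+k\theta)^{-1}I\}$. At a Brouwer fixed point, $Q_T+\theta I=\tau T$. The trace identity in (13) forces $\tau\ge1/k$. Hence, with $\lambda=m_1-2kb>\delta(\mathcal K)$,

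$$M_T^\top M_T\succeq\lambda Q_T-2kb\theta I,\qquad1/k-k\theta\le\operatorname{tr}Q_T\le1 .$$

Let $\theta\to0$. Along a subsequence, $Q_T\to Q\ne0$, and the functions $\mathbb E[\tilde W_T\mid H=\cdot\,]$ converge weakly in $L^2$ of Gaussian measure. Their limit $W(H)$ takes values in $\mathcal K$ and satisfies $\mathbb E\,W^\top W\preceq Q$. Moreover $M=\mathbb E\,H^\top W=\lim M_T$ satisfies $M^\top M\succeq\lambda Q$. This is a witness above level $\delta(\mathcal K)$, a contradiction. The claim is proved.

Fix $T$ as in the claim, and let $\mathcal W$ be the intersection of $\mathcal KT^{-1/2}$ with the unit ball. Since $\mathcal J\le0$ on $L^2(\mathcal W)$, the right side of (12) is at most $10(kN)^{1/3}$. The function

$$G_1\mapsto\mathbb E_{H_0}\max_{W\in\mathcal W}\{s\langle H_0,W\rangle-|G_1W|\}$$

is $1$-Lipschitz. So it is at most $11(kN)^{1/3}$ with probability at least $1-e^{-N^{2/3}/2}$. On this event, the set $S=\{W\in\mathcal W:G_1W=0\}$ has Gaussian width

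$$\omega(S):=\mathbb E_{H_0}\max_{W\in S}\langle H_0,W\rangle\le11k^{1/3}N^{4/9}.$$

Let $S_j$ be the set of unit vectors of the form $\sqrt k\,We_j$ with $W\in S$. By Jensen's inequality, $\omega(S_j)\le\sqrt k\,\omega(S)\le11kN^{4/9}$. Suppose a nonzero $W\in\mathcal KT^{-1/2}$ has $GW=0$. Scaling its longest column to length $k^{-1/2}$ shows that $\ker G_2$ meets some $S_j$.

Gordon's escape theorem [11], combined with Gaussian concentration, gives

$$\mathbb P(\ker G_2\cap S_j\ne\emptyset\mid G_1)\le\exp\Big(-\tfrac12\big(\sqrt{m_2-1}-\omega(S_j)\big)_+^2\Big).$$

Since $\sqrt{m_2-1}\ge14kN^{4/9}$, a union bound over $j$ proves (i).

### Part (ii)

**Lemma 6.** *Let $h\sim N(0,I_k)$, and let $v,u$ be square-integrable random vectors in $\mathbb R^k$ with $\mathbb E\langle u,v\rangle\le0$. Suppose $\mathbb E\,hv^\top=aI$ with $a>0$, and $M=\mathbb E\,hu^\top$ is positive semidefinite and nonzero. If $\lambda,\lambda'>0$ satisfy $\lambda\,\mathbb E\,vv^\top\preceq a^2I$ and $\lambda'\,\mathbb E\,uu^\top\preceq M^2$, then $\lambda+\lambda'\le1$.*

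*Proof.* The residuals $v-ah$ and $u-Mh$ are orthogonal to $h$. Their second-moment matrices are at most $(1/\lambda-1)a^2I$ and $(1/\lambda'-1)M^2$. Cauchy–Schwarz in each coordinate of an eigenbasis of $M$ gives

$$0\ge\mathbb E\langle u,v\rangle\ge a\operatorname{tr}M\,\Big(1-\sqrt{(1/\lambda-1)(1/\lambda'-1)}\Big).$$

Thus $(1-\lambda)(1-\lambda')\ge\lambda\lambda'$, as required. ∎

When $u$ is a function of $h$, we can always make $M$ positive semidefinite. Replacing $u(h)$ by $u(Oh)$, with $O$ orthogonal, replaces $M$ by $O^\top M$ and leaves $M^\top M$ unchanged.

Take a witness $(W,H)$ at a level $\lambda>\delta(\mathcal K)-1$. Let $V'$ be the range of $\mathbb E\,W^\top W$ and let $l=\dim V'$. The matrix $M$ is injective on $V'$. Choose $C\in\mathbb R^{k\times l}$ with range $V'$ such that $MC$ has orthonormal columns. Then $(WC,HMC)$ is a witness at level $\lambda$ for the closed convex cone

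$$\mathcal K'=\{W'C:W'\in\mathcal K\text{ has all rows in }V'\},$$

and its cross-moment matrix is $I_l$.

Compare this with any witness for the polar cone $\mathcal K'^\circ$. Write both as functions of one Gaussian matrix, rotating as above, and apply Lemma 6 to a uniformly random row. This gives $\delta(\mathcal K'^\circ)\le N-\lambda$.

Let $\mathcal N=\ker G$, and let $\mathcal N_1\subset\mathcal N$ be the kernel after adding one more Gaussian row. The space $\mathcal N_1^\perp$ is uniformly distributed, with codimension

$$N-m-1\ge\delta(\mathcal K'^\circ)+\Delta_0.$$

By (i), with the stated probability $\mathcal K'^\circ\cap(\mathcal N_1^\perp)^l=\{0\}$. The convex cone $\mathcal K'+\mathcal N_1^l$ then has trivial polar, so it is the whole space. Decomposing an element of $\mathcal N^l\setminus\mathcal N_1^l$ gives a nonzero element of $\mathcal K'\cap\mathcal N^l$. Multiplication by $C$ is injective on matrices with rows in $V'$, so this lifts to a nonzero $W'\in\mathcal K$ with $GW'=0$. ∎

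## 6. Proof of Theorem 5

### Conditioning

Both events are invariant under invertible affine changes of $x$, so take $x_i\sim N(0,I_p)$. Write the slope matrix as $O\Gamma_n^{1/2}$, where $O$ has $K$ orthonormal columns and $\Gamma_n\to\Gamma$. Put $z_i=(1,O^\top x_i)$. As in [18], we keep all $K$ Gaussian coordinates even when $\Gamma_n$ is singular.

After a rotation the design is $[Z,G]$. Here $Z$ has rows $z_i$, and $G\in\mathbb R^{n\times(p-K)}$ is standard Gaussian and independent of $Z$ and the labels.

Generate the labels for all $n$ from one i.i.d. sequence of the $z_i$ and uniform variables. Use the same variables to generate labels $y_i^\infty$ from the limiting model. The set $\mathcal B_n=\{i\le n:y_i\ne y_i^\infty\}$ has expected size $o(n)$.

Every label has positive probability given $z$, and $\bigcap_jC_j=\{0\}$. So $\mathbb E\operatorname{dist}^2(Fz,C_y)>0$ whenever $F\ne0$. The uniform law of large numbers on $\{|F|=1\}$ gives $c>0$ such that, with probability tending to one,

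$$\sum_i\operatorname{dist}^2(Fz_i,C_{y_i})\ge cn|F|^2\quad\text{for all }F.\tag{14}$$

Let $\mathcal C=\prod_iC_{y_i}\subset\mathbb R^{n\times k}$, and let $\Pi$ be the projection onto $\operatorname{col}(Z)^\perp$. Define the polyhedral cones

$$\mathcal K_n=\Pi\mathcal C,\qquad\mathcal D_n=\{U\in\mathcal C^*:Z^\top U=0\}.$$

Their columns lie in a space of dimension $N=n-K-1$. In computing $\delta$ we may use an $n\times k$ Gaussian matrix $H$, with rows $h_i$, since only $\Pi H$ matters.

By [1], the MLE exists exactly when no nonzero element of $\mathcal C$ has all its columns in $\operatorname{col}[Z,G]$. Under (14), this holds exactly when no nonzero element of $\mathcal K_n$ has all its columns in $\operatorname{col}(\Pi G)$. That subspace is uniformly distributed in $\operatorname{col}(Z)^\perp$, with codimension $n-p-1$.

By the separating hyperplane theorem, the data are separable exactly when no nonzero $U\in\mathcal D_n$ has $G^\top U=0$.

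Apply Theorem 4 conditionally on $Z$ and the labels. Parts (i) and (ii) follow once we prove that, in probability,

$$\delta(\mathcal K_n)/n\to1-\kappa_{\rm MLE},\qquad\delta(\mathcal D_n)/n\to\kappa_{\rm sep}.\tag{15}$$

### Upper bounds in (15)

Passing to subsequences, fix a realisation on which (14) eventually holds, $\max_i|z_i|^2=o(n)$, and the empirical law of $(z_i,y_i)$ converges with its second moments.

Suppose $\mathcal K_n$ has witnesses $(\bar W,H)$ at level $n\lambda$, where $\lambda>0$. Normalise them so that $\mathbb E|\bar W|^2=n$. Along a further subsequence,

$$n^{-1}\mathbb E\,H^\top\bar W\to M,\qquad n^{-1}\mathbb E\,\bar W^\top\bar W\to Q,\qquad M^\top M\succeq\lambda Q,\qquad\operatorname{tr}Q=1 .$$

Choose a random $F$ with $\bar W+ZF^\top\in\mathcal C$. By (14), $\mathbb E|F|^2\le1/c$. Put $v_i=\mathbb E[\bar W_i+Fz_i\mid h_i]\in C_{y_i}$. Since the $h_i$ are independent,

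$$\sum_i\mathbb E\big|\mathbb E[F\mid h_i]-\mathbb EF\big|^2\le1/c.$$

Therefore $v_i-(\mathbb EF)z_i$ differs from $\mathbb E[\bar W_i\mid h_i]$ by $o(1)$ in mean square, averaged over $i$.

For a uniform index $I$, take a subsequential weak limit $(z,y,h,v)$ of $(z_I,y_I,h_I,v_I)$, along which $\mathbb EF\to F_0$. Then $v\in C_y$, and $M_v=M$ by uniform integrability. By Jensen's inequality and Fatou's lemma,

$$\mathbb E\,\bar v\bar v^\top\preceq\mathbb E(v-F_0z)(v-F_0z)^\top\preceq Q .$$

Thus $\lambda(v)\ge\lambda$, which proves the upper bound for $\mathcal K_n$.

For $\mathcal D_n$ use the same argument with $F=0$. The constraint $\mathbb E\,v_Iz_I^\top=0$ passes to the limit by uniform integrability.

### Lower bounds in (15)

Let $v(z,y,h)$ be feasible for one of the suprema in (3), with $\lambda(v)>0$. Write $v=Fz+\bar v$, and let $V'$ be the range of $\mathbb E\,\bar v\bar v^\top$. Put $v_i=v(z_i,y_i^\infty,h_i)$, and let $Y$ be the matrix with rows $v_i-Fz_i$.

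It suffices to construct $\bar W$ in the relevant cone, with all rows in $V'$, such that $\mathbb E|\bar W-Y|^2=o(n)$. Indeed, conditionally on the data, its two moment matrices divided by $n$ then converge in probability to $M_v$ and $\mathbb E\,\bar v\bar v^\top$. They vanish on $V'^\perp$, and $\mathbb E\,\bar v\bar v^\top$ is positive definite on $V'$. So $\bar W$ is a witness at level $n(\lambda(v)-o_{\mathbb P}(1))$.

*For $\mathcal K_n$.* Set $W_i=v_i$ for $i\notin\mathcal B_n$. For $i\in\mathcal B_n$, let $W_i$ be the shortest vector in $C_{y_i}\cap(Fz_i+V')$. This polyhedron is almost surely nonempty, because every label has positive conditional probability.

Hoffman's bound says that, for fixed $A$, a nonempty polyhedron $\{x:Ax\le b\}$ contains a point of norm $O(|b|)$. So $|W_i|=O(|z_i|)$ on $\mathcal B_n$, and the modification costs $o(n)$ in mean square.

Take $\bar W=\Pi W=\Pi(W-ZF^\top)$, whose rows lie in $V'$. Since $\mathbb E\,\bar vz^\top=0$, the law of large numbers and uniform integrability of $|Y|^2/n$ give $\mathbb E|Y-\Pi Y|^2=o(n)$. Hence $\mathbb E|\bar W-Y|^2=o(n)$.

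*For $\mathcal D_n$.* Here $F=0$. Reset $v_i=0$ for $i\in\mathcal B_n$, and put $a_i=v_iz_i^\top$. We enforce the linear constraint by reweighting:

$$\bar W_i=\Big(1+\frac{\langle\tau,a_i\rangle}{1+|a_i|}\Big)v_i,\qquad\text{where}\quad\sum_i\frac{\langle\tau,a_i\rangle\,a_i}{1+|a_i|}=-\sum_ia_i .$$

Divide the equation for $\tau$ by $n$. Its right side tends to zero in probability. Its linear operator converges to one that is positive definite on the span of the support of $vz^\top$. So a solution exists with probability tending to one, and $\tau\to0$ in probability.

Set $\bar W=0$ unless this solution exists and $|\tau|\le1$. Then $\bar W\in\mathcal D_n$, and uniform integrability gives $\mathbb E|\bar W-Y|^2=o(n)$. This proves (15).

### The formula (4)

The convex function $F\mapsto\mathbb E\operatorname{dist}^2(h+Fz,C_y)$ is coercive, since by Jensen's inequality it is at least $\mathbb E\operatorname{dist}^2(Fz,C_y)$. Let $F$ be a minimiser and let $k\kappa_0$ be the minimum. Then $0<\kappa_0<1$.

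Let $v$ be the projection of $h+Fz$ onto $C_y$, and put $u=v-h-Fz$. Moreau's decomposition gives $u\in C_y^*$ and $\langle u,v\rangle=0$. Optimality of $F$ gives $\mathbb E\,uz^\top=0$. Hence

$$\bar v=h+u,\qquad\mathbb E\langle h,u\rangle=-\mathbb E|u|^2=-k\kappa_0.$$

The matrices $\mathbb E\,uu^\top$ and $\mathbb E\,hu^\top$ are multiples of the identity on $V$. For $K=2$ this is automatic. In the symmetric model, first average $F$ over permutations of the classes; both matrices then commute with all permutations. Therefore

$$M_u=-\kappa_0I,\qquad\mathbb E\,uu^\top=\kappa_0I,\qquad M_v=\mathbb E\,\bar v\bar v^\top=(1-\kappa_0)I .$$

So $\lambda(u)=\kappa_0$ and $\lambda(v)=1-\kappa_0$.

Finally, any $v'$ and $u'$ feasible for the two suprema in (3) satisfy $\mathbb E\langle\bar v',-u'\rangle\le0$. Rotating the argument $h$ preserves feasibility. Lemma 6 applied to $(-u,\bar v')$ gives $\lambda(v')\le1-\kappa_0$. Applied to $(\bar v,-u')$, it gives $\lambda(u')\le\kappa_0$. This proves (4). ∎
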